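\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\tr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hilb}{Hilb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Problem}[Theorem]{Problem}

\begin{document}
\title{Retracts and Poincar\'e series of normal toric rings}
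\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Poincar\'e series of a normal toric ring need not be rational. In fact, the Hilbert series of any finitely presented graded ring generated in degree one is encoded in the Poincar\'e series of a normal lattice polytope, and also in that of a lattice simplex. In particular, there are abelian quotient singularities with transcendental Poincar\'e series. The series are computed along chains of algebra retracts.
\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be a field, $L$ a lattice, and $\sigma\subset L_\RR$ a pointed rational cone. The monoid algebra $S=\KK[\sigma\cap L]$ is called a \emph{normal toric ring}. If $\sigma$ is the cone over a lattice polytope $Q$, then $S$ is the \emph{Ehrhart ring} of $Q$, which we denote by $\KK[Q]$. The polytope is \emph{normal} if $\KK[Q]$ is generated in degree one. The \emph{Poincar\'e series} of $S$ is
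\[
P_S(s):=\sum_{i\geq 0}\dim_\KK\Tor_i^S(\KK,\KK)\,s^i.
\]

Serre and Kaplansky asked whether the Poincar\'e series of a local ring is always a rational function, and Anick \cite{An} found a counterexample. For monoid algebras the coefficients are sums of Betti numbers of intervals in the monoid (see \cite{PRS}), and the question has its own history. The series is rational for Koszul algebras and, by Gasharov, Peeva and Welker \cite{GPW}, for generic toric rings. On the other hand, Roos and Sturmfels \cite{RS} found a projective monomial curve with irrational Poincar\'e series. An affine monomial curve was given by Fr\"oberg and Roos \cite{FR}, and a Gorenstein one by L\"ofwall, Lundqvist and Roos \cite{LLR}.

These examples have dimension at most two and are not normal. To our knowledge it has remained open whether \emph{every normal toric ring has a rational Poincar\'e series}. We refer to Peeva's survey \cite{Pe} for this circle of problems, and to Braun and Davis \cite{BD}, who studied the question for Ehrhart rings and proved rationality for a family of lattice simplices.

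We answer the question in the negative, over every field, by proving a universality theorem. Let $G$ be a quotient of the free associative ring on $g$ generators of degree one by finitely many homogeneous relations. We construct a normal polytope $Q$ and a lattice simplex $\Delta$ such that, for every $\KK$, each of the rings $S=\KK[Q]$ and $S=\KK[\Delta]$ satisfies an identity
\[
\frac1{P_S(s)}=\rho_0(s)+\rho_1(s)\Hilb_{G\otimes\KK}(s^{4g})
\]
with rational functions $\rho_0$ and $\rho_1\neq0$ (see Theorem~\ref{main}). Hilbert series of finitely presented algebras are the natural comparison class here: Anick and Gulliksen \cite{AG} showed that, up to rational dependence, they account for the Poincar\'e series of all local rings.

Our starting point is the method of R\"omer and Saeedi Madani \cite{RSM}, who study the syzygies of a toric ring by finding a simpler ring in it as an algebra retract, either on a face of the polytope or in some other way. They use this to bound Betti numbers of cut algebras. We prescribe the retract and build the toric ring around it, in such a way that the bounds can be replaced by exact formulas. For $Q$ we use face retracts. For $\Delta$ we use a retract of an Artinian reduction.

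We now describe the contents of the sections. Section~\ref{prelim} collects notation and facts on graded algebras, normal toric rings and retracts. It ends with a formula for the Poincar\'e series of certain finite extensions of Koszul algebras.

In Section~\ref{rees} we bound the regularity of modules over truncated Rees algebras. In Section~\ref{face} these bounds are used to pass from an integrally closed monomial ideal to a normal polytope whose Poincar\'e series records the top strand of the resolution of the ideal.

In Section~\ref{ideals} we construct such an ideal from the ring $G$, and in Section~\ref{simplices} we pass from normal polytopes to simplices.

Section~\ref{applications} contains the main theorem. We also obtain a normal polytope which is Koszul exactly in characteristic different from two. In Section~\ref{examples} we work out a transcendental example and pose a problem.

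\section{Preliminaries and notation}\label{prelim}

This section fixes the language of the paper. For Laurent series $f,g\in\QQ((s))$ we write $f\doteq g$ if $f=\rho_1g$, and $f\sim g$ if $f=\rho_0+\rho_1g$, where $\rho_0,\rho_1\in\QQ(s)$ and $\rho_1\neq0$. Both are equivalence relations. For $a\in\ZZ$ we set $a^+:=\max(a,0)$ and $a^-:=\max(-a,0)$.

\subsection{Graded algebras}
Unless stated otherwise, algebras are commutative, finitely generated and positively graded over $\KK$, with maximal graded ideal $\mm$. Modules are graded and finitely generated. We refer to \cite{Av,CDR} for background.

The \emph{$j$-th strand} of an $A$-module $M$ is $\bigoplus_i\Tor_i^A(M,\KK)_{i+j}$. We put
\[
\delta_j^A(M):=\sum_i\dim_\KK\Tor_i^A(M,\KK)_{i+j}\,s^i,\qquad P^A_M:=\sum_j\delta^A_j(M),
\]
so that $P_A=P^A_\KK$. The same notation is used for bounded complexes. The regularity $\reg_AM$ is the supremum of the indices of the nonzero strands. The module is \emph{linear} if it has at most one nonzero strand, and $A$ is \emph{Koszul} if $\KK$ is linear. Koszul algebras are generated in degree one.

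Let $t_i^A(M)$ be the top degree of $\Tor^A_i(M,\KK)$. An exact sequence $\cdots\to M_1\to M_0\to M\to0$ gives
\begin{equation}\label{tq}
t_q^A(M)\leq\max_{0\leq i\leq q}t^A_{q-i}(M_i).
\end{equation}
If $x\in\mm\setminus\mm^2$ is a homogeneous nonzerodivisor with $xM=0$, then by \cite[Proposition~3.3.5]{Av}
\begin{equation}\label{nagata}
P^A_M=(1+s)P^{A/(x)}_M.
\end{equation}

Now let $A$ be Koszul. Then $P_A=1/\Hilb_A(-s)$, and
\begin{equation}\label{euler}
\sum_j(-s)^j\delta_j^A(M)=\Hilb_M(-s)/\Hilb_A(-s).
\end{equation}
By Avramov and Eisenbud \cite{AE}, $\reg_AM\leq\max\{i+j:H^i_\mm(M)_j\neq0\}$. A module of finite length has strands only in degrees in which it is nonzero. Hence the inclusion $M_{\geq r}\subset M$ is bijective on all strands $j>r$. In particular, the truncations $A_{\geq r}$ are linear.

The next lemma is standard; see \cite[Section~3]{CDR} for surjective maps.

\begin{Lemma}\label{finite}
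Let $E\to C$ be a finite homomorphism of graded algebras, where $E$ is Koszul and $\reg_EC\leq1$. Then every $C$-module which is linear over $E$ is linear over $C$. In particular, $C$ is Koszul.
\end{Lemma}

\begin{proof}
Let $M$ be such a module, generated in degree $j$. The kernel of the surjection $C\otimes_\KK M_j\to M$ lives in degrees $\geq j+1$ and has $E$-regularity at most $j+1$. So it is linear over $E$ and generated in degree $j+1$, and we can iterate.
\end{proof}

\subsection{Normal toric rings}
Let $C=\KK[\sigma\cap L]$, where $\sigma$ is full-dimensional. We grade $C$ by a linear form $\deg\colon L\to\ZZ$ which is positive on $\sigma\setminus\{0\}$, and denote its monomials by $X^u$. The ring $C$ is generated in degree one if and only if it is the Ehrhart ring of a normal polytope. A monomial ideal is \emph{integrally closed} if its set of exponents contains all lattice points of its convex hull.

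For $w\in L_\QQ$, let $D(w)$ be the $C$-module spanned by all $X^u$ with $u\in(w+\sigma)\cap L$. These are the \emph{conic} modules of Bruns and Gubeladze \cite{BG}. If $C$ is finite over a Koszul algebra $T$, then
\begin{equation}\label{conic}
\reg_TD(w)\leq\dim C+\deg w.
\end{equation}
Indeed, choose $n\geq 1$ with $nw\in L$. By the theorems of Hochster and Danilov--Stanley (see \cite[Chapter~6]{BG}), the finite extension $\KK[\sigma\cap\frac1nL]$ of $C$ is Cohen--Macaulay and its top local cohomology lives in negative degrees. It has $X^{-w}D(w)$ as a direct summand, so \eqref{conic} follows from \cite{AE}.

\subsection{Algebra retracts}
A graded subalgebra $A\subset B$ is a \emph{retract} of $B$ if there is a graded homomorphism $B\to A$ which is the identity on $A$. Through this map we regard $A$-modules as $B$-modules. A face of $\sigma$ gives a \emph{face retract} of $\KK[\sigma\cap L]$, where the monomials outside the face are sent to zero.

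Parts (a) and (b) below are due to Herzog \cite{He} and Gulliksen \cite{Gu}. We include a proof because it is needed for (c).

\begin{Lemma}\label{retract}
Let $A$ be a retract of $B$, and let $M$ be an $A$-module.
\begin{enumerate}
\item[(a)] $\Tor^B(M,\KK)\cong\Tor^A(M,\KK)\otimes_\KK\Tor^B(A,\KK)$ as bigraded vector spaces. If $B$ is Koszul, then so is $A$, and $\delta^B_j(M)\doteq\delta_j^A(M)$ for all $j$.
\item[(b)] If $B$ is the trivial extension $A\ltimes M$, then $P_B=P_A/(1-sP^A_M)$.
\item[(c)] If $A\subset E\subset B$ for a Koszul subalgebra $E$, then the natural map $\Tor^E(M,\KK)\to\Tor^B(M,\KK)$ is injective.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $\bY$ and $\bZ$ be the minimal $B$-free resolutions of $\KK$ and $A$. The quasi-isomorphisms
\[
A\otimes_B\bY\longleftarrow\bZ\otimes_B\bY\longrightarrow\bZ\otimes_B\KK=\Tor^B(A,\KK)
\]
are $A$-linear through $A\subset B$. Hence the $A$-free complex $A\otimes_B\bY$ is homotopy equivalent to $\Tor^B(A,\KK)\otimes_\KK\mathbf W$, where $\mathbf W$ is the minimal $A$-free resolution of $\KK$. Tensoring with $M$ gives the isomorphism. If $B$ is Koszul, the case $M=\KK$ shows that $A$ is Koszul and that $\Tor^B(A,\KK)$ lies in strand $0$, with the rational series $P_B/P_A$.

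(b) By (a) we have $P^B_A=1+sP^B_M=1+sP^A_MP^B_A$ and $P_B=P_AP^B_A$.

(c) Let $\bX$ be the minimal $E$-free resolution of $\KK$. The bar complex identifies $\Tor_i^E(\KK,\KK)_i$ and $\Tor_i^B(\KK,\KK)_i$ with subspaces of $E_1^{\otimes i}$ and $B_1^{\otimes i}$. Since $E$ is Koszul, $\Tor^E(\KK,\KK)\to\Tor^B(\KK,\KK)$ is therefore injective. Thus the comparison map $B\otimes_E\bX\to\bY$ is split injective in each homological degree.

It follows that $\varphi\colon A\otimes_E\bX\to A\otimes_B\bY$ is injective. The $i$-th homology of the source lies in degree $i$, and the target has no boundaries there. So $H(\varphi)$ is injective. By the description of both complexes in (a), a graded $\KK$-linear left inverse of $H(\varphi)$ is induced by a chain map $\psi$. Then $\psi\varphi$ is a quasi-isomorphism of bounded below free complexes, hence a homotopy equivalence. Now tensor with $M$.
\end{proof}

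The following proposition says that certain extensions have the same Poincar\'e series as a trivial extension.

\begin{Proposition}\label{formula}
Let $B=\bigoplus_{i\geq0}B^i$ be a graded algebra with a second grading, so that $B^0$ is a retract and $B^1$ is a $B^0$-module. Let $E$ be a Koszul subalgebra with $B^0\subset E\subset B^0\oplus B^{\geq2}$, and let $B=E\oplus D$ for a finitely generated graded $E$-module $D$. Assume that $D$ has only the strands $1$ and $2$, and that the projection $D\to B^1$ is injective on strand $2$. Then, with $\varepsilon:=\delta_2^E(D)\Hilb_E(-s)$,
\begin{equation}\label{two}
\frac1{P_B}=\Hilb_B(-s)-(s+s^2)\varepsilon,\qquad
\frac1{\delta_0^B(\KK)}=\Hilb_B(-s)-s^2\varepsilon.
\end{equation}
\end{Proposition}

\begin{proof}
Let $\bX$ and $\bY$ be as in the previous proof. Then $\bY':=\bY/(B\otimes_E\bX)$ is a minimal complex of free $B$-modules with $H_{i+1}(\bY')\cong\Tor_i^E(D,\KK)$. We claim that
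\[
H(\bY')\longrightarrow\bY'/\mm\bY'
\]
is injective. This is clear for classes in strand $1$ of $D$, because $\mm\bY'_{i+1}$ vanishes in degree $i+1$.

For strand $2$, note that the projection $\partial\colon B\to B^1$ is a derivation which vanishes on $E$. Extend a basis of $\bX$ to a basis of $\bY$, and define $\partial\colon\bY\to B^1\otimes_B\bY$ coefficientwise. If $d$ denotes the differential, then $\theta:=\partial d-d\partial$ is $B$-linear, anticommutes with $d$, and vanishes on $B\otimes_E\bX$. So it is defined on $\bY'$. If $dy\in B\otimes_E\bX$, then $\theta(y)$ is homologous to $\partial(dy)$. Hence $\theta$ induces on homology the natural map
\[
\Tor^E(D,\KK)\longrightarrow\Tor^E(B^1,\KK)\longrightarrow\Tor^B(B^1,\KK).
\]
This map is injective on strand $2$, by the assumption and Lemma~\ref{retract}~(c).

Let $\bZ$ be the minimal $B$-free resolution of $B^1$. Lift $\theta$ along the surjective quasi-isomorphism $\bZ\otimes_B\bY\to B^1\otimes_B\bY$, and compose with $\bZ\otimes_B\bY\to\bZ\otimes_B\KK$. The resulting map kills $\mm\bY'$ and induces the same map on homology. This proves the claim.

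A graded $\KK$-linear projection $\bY'/\mm\bY'\to H(\bY')$ now gives a quasi-isomorphism $\bY'\to H(\bY')$. Thus $\bY'/\mm\bY'\cong H(\bY')\otimes_\KK\Tor^B(\KK,\KK)$. Writing $\delta_j=\delta_j^E(D)$, we obtain
\[
P_B=P_E+s(\delta_1+\delta_2)P_B,\qquad \delta_0^B(\KK)=P_E+s\,\delta_1\,\delta_0^B(\KK).
\]
By \eqref{euler} we have $(1-s\delta_1)\Hilb_E(-s)=\Hilb_B(-s)-s^2\varepsilon$, and \eqref{two} follows.
\end{proof}

\section{Some properties of truncated Rees algebras}\label{rees}

Here we prove the regularity bounds needed later. The argument follows the pattern used for Veronese and diagonal subalgebras in \cite{CHTV} and \cite[Section~3]{CDR}.

Let $A$ be a Koszul algebra. We give $T=A[z_1,\dots,z_p]$ the bigrading in which $A_j$ has bidegree $(j,0)$ and each $z_i$ has bidegree $(0,1)$. Fix an integer $n\geq1$, called the \emph{step}. For a bigraded $T$-module $M$ and $a,b\in\ZZ$, set
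\[
M\tr{a,b}:=\bigoplus_{j,k\geq0}M_{(a+nk+j,\;b+nk)},
\]
where the displayed summand has degree $j+k$. Then $E:=T\tr{0,0}$ is a graded algebra with retract $A$, and $M\mapsto M\tr{a,b}$ is an exact functor to graded $E$-modules. Separating the terms with $k=0$ gives an exact sequence
\begin{equation}\label{step}
0\to M\tr{a+n,b+n}(-1)\to M\tr{a,b}\to\bigoplus_{j\geq0}M_{(a+j,b)}\to0,
\end{equation}
whose last term is an $A$-module.

\begin{Lemma}\label{trunc}
With this notation we have:
\begin{enumerate}
\item[(a)] $E$ is Koszul, and $\reg_ET\tr{a,b}\leq a^-+b^-$ for all $a,b$.
\item[(b)] Let $m\geq0$. If $M$ lives in nonnegative bidegrees and $\reg_TM\leq m$ for the total grading, then $\reg_EM\tr{m,m}\leq0$.
\end{enumerate}
In particular, these $E$-modules are finitely generated.
\end{Lemma}

\begin{proof}
(a) We show by induction on $q\geq 0$ that $t_q^E(T\tr{a,b})\leq q+a^-+b^-$ for all $a,b$. Assume this for all indices less than $q$. The kernel of $E\to A$ is $T\tr{n,n}(-1)$, so $t_i^E(A)\leq i$ for $i\leq q$. By \eqref{tq}, every $A$-module $N$ satisfies
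\begin{equation}\label{base}
t_q^E(N)\leq q+\reg_AN.
\end{equation}

First let $a,b\geq0$. The ideal $A_{\geq a}\otimes_\KK(z_1,\dots,z_p)^b$ of $T$ has a free resolution whose $i$-th term is a sum of modules $T(-a-a',-b-b')$ with $a',b'\geq0$ and $a'+b'=i$. Applying $\tr{a,b}$, we get a resolution of $T\tr{a,b}$ whose $i$-th term is a sum of modules $T\tr{-a',-b'}$. Its zeroth term is free and generated in degree $0$. So \eqref{tq} and the induction hypothesis give $t_q^E(T\tr{a,b})\leq q$.

For the other pairs we use a second induction, on $a^-+b^->0$. This number drops when $(a,b)$ is replaced by $(a+n,b+n)$. For $M=T$, the last term of \eqref{step} is a sum of copies of $A_{\geq a}(a)$, whose $A$-regularity is at most $a^-$. So \eqref{step} and \eqref{base} give the bound. Finally, \eqref{base} for $N=\KK$ shows that $E$ is Koszul.

(b) The $i$-th term of the minimal resolution of $M$ is a sum of modules $T(-a,-b)$ with $a,b\geq0$ and $a+b\leq m+i$. For these, $(m-a)^-+(m-b)^-\leq i$. Now apply (a) and \eqref{tq}.
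\end{proof}

For $p=1$ and an $A$-module $N$ we abbreviate
\[
N\tr r:=(N\otimes_\KK\KK[z])\tr{r,0}=\bigoplus_{k\geq0}N_{\geq r+nk}\,z^{nk}.
\]
Then \eqref{step} takes the form
\begin{equation}\label{step1}
0\to N\tr{r+n}(-1)\to N\tr r\to N_{\geq r}(r)\to0.
\end{equation}

\begin{Lemma}\label{onevar}
Let $p=1$ and $n\geq2$.
\begin{enumerate}
\item[(a)] If $\reg_AN\leq r$, then $\reg_EN\tr r\leq0$.
\item[(b)] Suppose that $N$ is generated in degrees $\leq r$ and $\reg_AN\leq r+1$. Then $N\tr r$ is generated in degree $0$, has regularity at most $1$, and $N\tr r\to N_{\geq r}(r)$ is bijective on strand $1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Apply $\tr r$ to the minimal resolution of $N$, and use Lemma~\ref{trunc}~(a) and \eqref{tq}.

(b) We may assume that $N=N_{\geq r}$. By (a) and Lemma~\ref{retract}~(a), the outer terms of \eqref{step1} have regularity at most $1$. This gives the bound on the regularity and the surjectivity on strand $1$.

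Take an exact sequence $0\to N'\to F\to N\to0$ with $F$ free and generated in degree $r$. The $E$-module $F\tr r$ is free and generated in degree $0$. Hence $N\tr r$ is generated in degree $0$, and the connecting map embeds its strand $1$ into strand $2$ of $N'\tr r$. Since $\reg_AN'\leq r+2\leq r+n$, part (a) and \eqref{step1} show that the latter embeds into strand $2$ of $N'(r)$. By naturality, the composite factors through strand $1$ of $N(r)$. This proves the injectivity.
\end{proof}

\section{Face retracts of normal polytopes}\label{face}

We now turn a monomial ideal into a normal polytope. Turning the syzygies of an ideal into those of a domain by an algebra of Rees type is an idea of McCullough and Peeva \cite{MP}. Their Rees-like algebras are in general not normal, and we use a different construction with two stages.

\begin{Theorem}\label{transfer}
Let $A$ be the Ehrhart ring of a normal polytope, and assume that $A$ is Koszul. Let $J\neq0$ be an integrally closed monomial ideal of $A$ which is generated in degree $d$ and satisfies $\reg_AJ\leq d+3$. Then there is a normal polytope $Q$ such that $A$ is a face retract of $B=\KK[Q]$ and the formulas \eqref{two} hold with
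\[
\varepsilon\doteq\delta^A_{d+3}(J).
\]
The polytope $Q$ depends only on the exponent sets of $A$ and $J$, and not on $\KK$.
\end{Theorem}

\begin{proof}
\textbf{Step 1. From $J$ to a conic module.} Write $A=\KK[\sigma\cap L]$ and $J=(X^{u_1},\dots,X^{u_p})$ with $\deg u_i=d$. Let $\widehat\sigma\subset L_\RR\times\RR$ be the cone spanned by $\sigma\times\{0\}$ and the points $(u_i,1)$. Let $R:=\KK[\widehat\sigma\cap(L\times\ZZ)]$, where $(u,k)$ has bidegree $(\deg u-dk,\,k)$. The part of $R$ with $k=0$ is $A$. The part with $k=1$ is $J(d)$, because $J$ is integrally closed.

The ring $R$ is finite over $T=A[z_1,\dots,z_p]$ via $z_i\mapsto X^{(u_i,1)}$. Put $n:=\dim R\geq2$. Then $\reg_TR\leq n$ by \eqref{conic}. We apply Section~\ref{rees} with step $n$ and set $C:=R\tr{0,0}$. It has $A$ as a retract, and \eqref{step} gives exact sequences of $C$-modules
\begin{gather*}
0\to R\tr{n,n}(-1)\to C\to A\to0,\\
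0\to R\tr{n+1,n+1}(-1)\to R\tr{1,1}\to J_{\geq d+1}(d+1)\to0.
\end{gather*}
By Lemma~\ref{trunc}, both left terms are linear over $T\tr{0,0}$ and generated in degree $1$. So $C$ has regularity at most $1$ over this Koszul algebra. By Lemma~\ref{finite}, $C$ is Koszul and the left terms are linear over $C$. The second sequence and Lemma~\ref{retract}~(a) now show that $R\tr{1,1}$ is generated in degrees $\leq1$, that its $C$-regularity is at most $2$, and that $\delta^C_2(R\tr{1,1})\doteq\delta^A_{d+3}(J)$.

By definition, $C=\KK[\sigma_C\cap L_C]$ with
\[
L_C=L\times n\ZZ,\qquad\sigma_C=\{(u,k)\in\widehat\sigma:\deg u\geq(d+1)k\},
\]
and the degree of $(u,k)$ in $C$ is $\deg u-(d+1)k+k/n$. The module $R\tr{1,1}$ is spanned by the points of $\sigma_C$ in $L\times(1+n\ZZ)$. Translation by $w:=(0,-1)$ identifies $R\tr{1,1}(-d-1)$ with the conic $C$-module $D(w)$. Here $nw\in L_C$ and $\deg w=d+1-1/n$.

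Put $r:=d+2$. We have shown that $D(w)$ is generated in degrees $\leq r$, and
\begin{equation}\label{stage1}
\deg w\leq r-1,\qquad\reg_CD(w)\leq r+1,\qquad\delta^C_{r+1}(D(w))\doteq\delta^A_{d+3}(J).
\end{equation}

\textbf{Step 2. From the conic module to a polytope.} The ring $B$ will also contain the modules $D(iw)$ for $2\leq i<n$. We first add variables, so that these become linear after truncation. Put $c:=\dim C$ and
\[
C':=C[y_1,\dots,y_c]=\KK[\sigma'\cap L'],\qquad w':=(w,\tfrac1n,\dots,\tfrac1n),\qquad r':=r+c.
\]
For $1\leq i<n$, the conic $C'$-module attached to $iw'$ is
\[
N_i=D(iw)\otimes_\KK y_1\cdots y_c\,\KK[y_1,\dots,y_c].
\]
Let $r_i:=i(r'-1)+1$, so that $r_1=r'$. Then $N_1$ is generated in degrees $\leq r_1$, has regularity at most $r_1+1$, and $\delta^{C'}_{r_1+1}(N_1)=\delta^C_{r+1}(D(w))$. For $i\geq2$, \eqref{conic} and \eqref{stage1} give
\[
\reg_{C'}N_i\leq2c+i(r-1)\leq r_i.
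\]

Let $B$ be the normal toric ring of the monoid
\[
\{(u,i)\in L'\times\ZZ:\ i\geq0,\quad u\in iw'+\sigma',\quad\deg u-i(r'-1)\geq i/n\}.
\]
We give $(u,i)$ the degree $\deg u-i(r'-1)$, which is positive except at the origin. The coordinate $i$ defines a second grading $B=\bigoplus B^i$ with $B^0=C'$. Thus $A\subset C\subset C'\subset B$ is a chain of face retracts.

Consider the integer
\[
n':=n(r'-1-\deg w')+1=n(r-1-\deg w)+(n-1)c+1\geq2.
\]
Let $0\leq i<n$ and $k\geq0$, and substitute $u'=u-knw'$ in $B^{i+kn}$. The defining conditions become $u'\in iw'+\sigma'$ together with
\[
\deg u'\geq kn'\quad\text{if }i=0,\qquad\qquad\deg u'\geq r_i+kn'\quad\text{if }i\geq1.
\]
The degree in $B$ is $\deg u'-kn'+k$ in the first case, and $\deg u'-r_i-kn'+k+1$ in the second. Hence, in the notation of Section~\ref{rees} for the algebra $C'$ and the step $n'$,
\[
B=E\oplus D,\qquad E=\bigoplus_{k\geq0}B^{kn}\cong C'[z]\tr{0,0},\qquad D\cong\bigoplus_{i=1}^{n-1}N_i\tr{r_i}(-1).
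\]

The algebra $E$ is Koszul by Lemma~\ref{trunc}, and $D$ is generated in degree $1$ by Lemma~\ref{onevar}. So $B$ is generated in degree one, that is, $B=\KK[Q]$ for a normal polytope $Q$. By Lemma~\ref{onevar} again, $D$ has only the strands $1$ and $2$, the second comes from $i=1$ alone, and $D\to B^1=(N_1)_{\geq r_1}(r_1-1)$ is bijective on it. Therefore Proposition~\ref{formula} applies. Using Lemma~\ref{retract}~(a) for $C'\subset E$, we get
\[
\varepsilon\doteq\delta_2^E(B^1)\doteq\delta^{C'}_{r_1+1}(N_1)\doteq\delta^A_{d+3}(J).\qedhere
\]
\end{proof}

\section{Monomial ideals from finitely presented algebras}\label{ideals}

Our next goal is to produce ideals to which Theorem~\ref{transfer} applies. Throughout this section let
\[
G=\ZZ\langle x_1,\dots,x_g\rangle/(f_1,\dots,f_l),
\]
where $g\geq 1$, the noncommuting variables have degree one, and the $f_j$ are homogeneous. We write $\Hilb_G$ for the Hilbert series of $G\otimes\KK$. Replacing the relations by their two-sided monomial multiples of a fixed large degree changes $\Hilb_G$ only by a polynomial. So we assume that all $f_j$ have the same degree $m\geq2$.

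Encoding an algebra in a module over a product of two free algebras is a classical device; see \cite{AG,Ja}. We need a module which is, in addition, homogeneous for the full multigrading of a normal toric ring. The following polygon supplies central elements which make this possible.

The parallelogram with vertices $(0,0),(1,1),(3,0),(2,-1)$ has six lattice points,
\[
v_0=(0,0),\ a=(1,0),\ b=(2,0),\ v_3=(3,0),\ y=(1,1),\ z=(2,-1).
\]
Like every lattice polygon it is normal. Its Ehrhart ring has Hilbert series $(1+3s+2s^2)/(1-s)^3$, and the corresponding generators satisfy
\[
a^2=v_0b,\qquad b^2=av_3,\qquad ab=yz=v_0v_3.
\]
Every edge contains $v_0$ or $v_3$, so these two elements form a regular sequence in this Cohen--Macaulay ring. Comparing Hilbert series, the quotient by them is $\KK[a,b,y,z]/(a^2,ab,b^2,yz)$.

Let $A$ be the tensor product of two copies of this Ehrhart ring, the second written with primes, and let $\bar A:=A/(v_0,v_3,v_0',v_3')$. Since $\bar A$ is defined by quadratic monomials, $\bar A$ and $A$ are Koszul over every field.

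The quadratic dual $U$ of $\bar A$ is a noncommutative algebra with one generator $\xi_x$ for each of the eight variables $x$. Its relations say that $\xi_y^2=\xi_z^2=\xi_{y'}^2=\xi_{z'}^2=0$, and that generators from different ones among the pairs $\{a,b\}$, $\{y,z\}$, $\{a',b'\}$, $\{y',z'\}$ anticommute. It is defined over $\ZZ$ and has a basis of words which does not depend on $\KK$. We give $\xi_x$ the multidegree of the monomial $x\in A$.

For $i=1,\dots,g$ put
\[
\alpha_i:=(\xi_a\xi_b)^{i-1}(\xi_b\xi_a)(\xi_a\xi_b)^{g-i},\qquad\tau:=(\xi_y\xi_z+\xi_z\xi_y)^g,
\]
and define $\beta_i$ and $\tau'$ in the same way from the primed variables. All these elements have degree $2g$. Since $ab=yz$, the elements $\alpha_1,\dots,\alpha_g,\tau$ have the same multidegree, and so do $\beta_1,\dots,\beta_g,\tau'$. Hence the right ideal
\[
\mathfrak a:=\sum_i(\alpha_i\tau'-\beta_i\tau)\,U+\sum_jf_j(\beta_1,\dots,\beta_g)\,U
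\]
is multigraded.

\begin{Lemma}\label{tape}
$\Hilb_{U/\mathfrak a}(s)\sim\Hilb_G(s^{4g})$.
\end{Lemma}

\begin{proof}
The $\alpha_i$ are distinct words of equal length. So $\KK\langle\xi_a,\xi_b\rangle$ is a free left module over the free algebra $\KK\langle\alpha_1,\dots,\alpha_g\rangle$, with basis the words that do not begin with any $\alpha_i$. In $\KK\langle\xi_y,\xi_z\rangle/(\xi_y^2,\xi_z^2)$ the element $\xi_y\xi_z+\xi_z\xi_y$ is central. It prolongs every nonempty alternating word by two letters, so it is a nonzerodivisor. Elements of even degree from different pairs commute. Hence $U$ is a free left module over its subalgebra
\[
W=\KK\langle\alpha_1,\dots,\alpha_g\rangle\otimes\KK\langle\beta_1,\dots,\beta_g\rangle\otimes\KK[\tau,\tau'].
\]
Let $N$ be the quotient of $W$ by the right ideal with the same generators as $\mathfrak a$. Then $\Hilb_{U/\mathfrak a}=\Hilb_N\Hilb_U/\Hilb_W\doteq\Hilb_N$.

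A monomial of $W$ has the form $\alpha_\omega\beta_{\omega'}\tau^h\tau'^{h'}$ with words $\omega,\omega'$ in $g$ letters. We attach to it the numbers $\ell=|\omega|+h$ and $\ell'=|\omega'|+h'$, and the word obtained by writing $\omega$ backwards and appending $\omega'$. Fix $\ell,\ell'\geq0$ and a word of length $n$. The monomials with these data correspond to the positions $p=|\omega|$ with
\[
(n-\ell')^+\leq p\leq\min(n,\ell),
\]
and such positions exist if and only if $n\leq\ell+\ell'$. The right multiples of the elements $\alpha_i\tau'-\beta_i\tau$ identify consecutive positions. The right multiples of $f_j(\beta)$ impose $f_j$ on the letters $p+1,\dots,p+m$, for every such position $p\leq n-m$.

Put $i=n-\ell'$, $j=n-\ell-m$ and $k=n-i^+-j^+$. The relations do not touch the first $i^+$ and the last $j^+$ letters, and they are imposed everywhere on the $k$ letters in between. So the triple $(n,\ell,\ell')$ contributes to $\Hilb_N$ the term
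\[
g^{i^++j^+}\dim_\KK(G\otimes\KK)_k\;t^{2k+|i|+|j|-m},\qquad t:=s^{2g}.
\]
The triples which occur correspond bijectively to the $(i,j,k)\in\ZZ^3$ with $k\geq0$ and $j^-\geq m-k$. With the rational function $\phi:=\sum_{i\in\ZZ}g^{i^+}t^{|i|}$, we obtain
\[
\Hilb_N=\frac{\phi}{1-t}\sum_{k=0}^{m-1}g^kt^k+t^{-m}\phi^2\sum_{k\geq m}\dim_\KK(G\otimes\KK)_k\,t^{2k}.\qedhere
\]
\end{proof}

Next we pass to a module of finite length. Let $q:=2gm-1$, so that $\mathfrak a$ is generated in degrees $\leq q+1$. Working over $\ZZ$, choose finitely many nonzero multihomogeneous elements
\[
e=\sum_{r,x}\mu^x_{e,r}\;r\otimes\xi_x\in U_q\otimes U_1
\]
which span the preimage of $\mathfrak a_{q+1}$ under multiplication. Here $r$ runs through the basis words of $U_q$. Let $M=M_q\oplus M_{q+1}$ be the $\bar A$-module in which the $r$ form a basis of $M_q$, the symbols $e$ form a basis of $M_{q+1}$, and
\[
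x\cdot r=\sum_e\mu^x_{e,r}\,e.
\]
It is a multigraded $A$-module. We set $\mu^x_{e,r}=0$ for $x\in\{v_0,v_3,v_0',v_3'\}$.

\begin{Lemma}\label{module}
$\delta^A_{q+1}(M)\sim\Hilb_G(s^{4g})$.
\end{Lemma}

\begin{proof}
Compute $\Tor^{\bar A}(M,\KK)$ with the linear resolution $\bar A\otimes U^*$ of $\KK$. The dual of strand $q$ is the cokernel of the map of right $U$-modules $M_{q+1}^*\otimes U\to U_q\otimes U$ given by the elements $e$. Since $U$ is quadratic, the kernel of $U_q\otimes U\to U_{\geq q}$ is generated by its part in $U_q\otimes U_1$. This part commutes with base change from $\ZZ$, because $U_{q+1}$ is $\ZZ$-free. So the cokernel is $U_{\geq q}/\mathfrak a_{\geq q+1}$, and $\delta_q^{\bar A}(M)\sim\Hilb_{U/\mathfrak a}$.

Over $A$ and over $\bar A$, the module $M$ has only the strands $q$ and $q+1$. Thus \eqref{euler} and \eqref{nagata} give $\delta^A_{q+1}(M)\sim P^A_M\sim P^{\bar A}_M\sim\delta^{\bar A}_q(M)$. Now use Lemma~\ref{tape}.
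\end{proof}

Finally, we replace $M$ by a monomial ideal. We use a labeled cell complex, in the spirit of the cellular resolutions of \cite{BS}.

\begin{Proposition}\label{ideal}
There are a polynomial extension $A'$ of $A$ and an integrally closed monomial ideal $J\neq0$ of $A'$, generated in one degree $d$, such that
\[
\reg_{A'}J\leq d+3\qquad\text{and}\qquad\delta^{A'}_{d+3}(J)\sim\Hilb_G(s^{4g}).
\]
The exponent set of $J$ does not depend on $\KK$.
\end{Proposition}

\begin{proof}
Let $\bF\colon F_1\to F_0$ be the following multigraded complex of free $A$-modules. The basis of $F_0$ consists of all $r$ and all $e$. The basis of $F_1$ consists of the pairs $(r,x)$, where $x$ is a monomial of degree one of $A$, and $(r,x)$ is sent to $xr-\sum_e\mu^x_{e,r}e$.

Let $\bF'$ be the part of $\bF$ of internal degree $\geq q+2$. The differential of $\bF/\bF'$ is injective with cokernel $M$, and $\bF\otimes_A\KK$ vanishes in internal degrees $\geq q+2$. Therefore
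\[
\Tor_i^A(\bF',\KK)_{i+j}\cong\Tor^A_{i+1}(M,\KK)_{i+j}\qquad\text{for }i\geq0,\ j\geq q+2.
\]
So $\bF'$ has no strand above $q+2$, and $\delta^A_{q+2}(\bF')\sim\delta^A_{q+1}(M)$.

The multidegree of a basis element $\gamma$ of $\bF$ is the exponent of a monomial $X^\gamma\in A$. Put $I_\gamma:=(X^\gamma)_{\geq q+2}$. This ideal is integrally closed, linear, and generated in degree $q+2$. The terms of $\bF'$ are the direct sums of these ideals, and the entries of its differential are integer multiples of inclusions.

Form a cell complex with one vertex, one loop for each basis element of $F_0$, and one disc for each $(r,x)$, attached along the word $r\prod_ee^{-\mu^x_{e,r}}$. Triangulate it so that the closed cells are subcomplexes, and let $\{1,\dots,\nu\}$ be the vertex set. We label each subset $\Sigma$ of the vertex set by an ideal $I_\Sigma\subset A$ as follows:
\begin{itemize}
\item the empty set and the original vertex have label $A$;
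\item a simplex whose relative interior lies in the open cell $\gamma$ has label $I_\gamma$;
\item a nonface has label $0$.
\end{itemize}
Then $I_{\Sigma'}\subset I_\Sigma$ whenever $\Sigma\subset\Sigma'$. Consider the augmented simplicial chain complex $\bigoplus_\Sigma I_\Sigma$, with $I_\Sigma$ in homological degree $|\Sigma|$. Subdivision of cells defines a map to it from $\bF'$, placed in homological degrees $2$ and $3$. This is a quasi-isomorphism: in multidegree $u$ it compares the reduced cellular and simplicial chains of the subcomplex of cells whose label contains $X^u$.

Let $A':=A[\zeta_{ik}:1\leq i\leq\nu,\ 1\leq k\leq5]$, put $\zeta_i:=\zeta_{i1}\cdots\zeta_{i5}$, and define
\[
I:=\sum_\Sigma\Big(\prod_{i\notin\Sigma}\zeta_i\Big)I_\Sigma A'.
\]
A monomial $X^u\zeta^v$ lies in $I$ if and only if $X^u\in I_{\Sigma(v)}$, where $\Sigma(v)$ is the set of all $i$ such that $v_{ik}=0$ for some $k$. Suppose that the lattice point $(u,v)$ is a convex combination, with positive weights, of exponents $(u',v')$ of $I$. Then $\Sigma(v)\subset\Sigma(v')$, and so $X^{u'}\in I_{\Sigma(v)}$, for each of them. Hence $X^u\in I_{\Sigma(v)}$. Thus $I$ is integrally closed. It is generated in degrees at most
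\[
d:=q+2+5(\nu-1).
\]

The ring $A'$ is free over $A[\zeta_1,\dots,\zeta_\nu]$, and $I$ is extended from the ideal $I_0$ of this subring given by the same formula. So $\Tor^{A'}(I,\KK)\cong\Tor^A(\mathbf K,\KK)$, where $\mathbf K$ is the Koszul complex of $\zeta_1,\dots,\zeta_\nu$ on $I_0$. We decompose $\mathbf K$ by the exponents of the $\zeta_i$. A summand in which some exponent is at least two is exact. The summand belonging to $\prod_{i\notin\Sigma}\zeta_i$ has the terms $I_{\Sigma'}$, for $\Sigma'\supset\Sigma$, in homological degree $|\Sigma'\setminus\Sigma|$, with internal degrees raised by $5(\nu-|\Sigma|)$.

If $\Sigma\neq\emptyset$, this summand contributes only to strands $\leq d$. For $\Sigma=\emptyset$ it is the chain complex above, so it contributes the strands of $\bF'$ with indices raised by $5\nu-2$. Since $q+5\nu=d+3$, we get
\[
\reg_{A'}I\leq d+3\qquad\text{and}\qquad\delta^{A'}_{d+3}(I)=s^2\delta^A_{q+2}(\bF').
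\]
By Lemma~\ref{module}, the ideal $J:=I_{\geq d}$ has the required properties.
\end{proof}

\section{Retracts from lattice simplices}\label{simplices}

The faces of a simplex are simplices, so face retracts cannot carry a general polytope into a simplex. We work instead with the quotient of the Ehrhart ring by the vertices, which was also the tool in \cite{BD}. We show that for every normal polytope $Q$, the ring $\KK[Q]/\mm^3$ is a retract of such a quotient.

Let $\KK[Q]=\KK[\sigma\cap L]$, and let $\cA$ be the set of lattice points of degree one in $\sigma$. For a prime $p$, let $\mathcal X_p$ be the set of characters $\chi\colon L/pL\to\RR/\ZZ$ with
\begin{equation}\label{half}
0<\{\chi(u)\}<\tfrac12\qquad\text{for all }u\in\cA,
\end{equation}
where $\{\cdot\}$ is the representative in $[0,1)$. The passage to a limit torus in the next proof is of the kind used by Lawrence \cite{La}.

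\begin{Lemma}\label{carry}
For all sufficiently large primes $p$ we have:
\begin{enumerate}
\item[(a)] $\mathcal X_p$ generates the character group of $L/pL$.
\item[(b)] Let $h_1,h_2,h_3\in L/pL$ be nonzero with sum $0$. If $\sum_i\{\chi(h_i)\}\neq2$ for all $\chi\in\mathcal X_p$, then two of the $h_i$ lie in the image of $\cA$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Condition \eqref{half} defines an open neighborhood of $\frac14\deg$ in $\Hom(L,\RR/\ZZ)$. For large $p$ it contains a $p$-torsion point together with its translates by $\frac1p$ times the vectors of a fixed basis of $\Hom(L,\ZZ)$.

(b) Suppose that there are counterexamples for infinitely many $p$. Extend the projection $L\to L/pL$ to $\pi_p\colon L\oplus\ZZ^2\to L/pL$ by sending the two new basis vectors to $h_1,h_2$. By a diagonal argument we may pass to a subsequence along which each vector lies in $\ker\pi_p$ either for almost all $p$ or for finitely many $p$. The vectors of the first kind form a saturated subgroup which meets $L$ in $0$. Being finitely generated, it lies in $\ker\pi_p$ for large $p$. The quotient by it is a lattice $L'\supset L$. It contains nonzero elements $\eta_1,\eta_2,\eta_3$ with sum $0$, which map to $h_1,h_2,h_3$.

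For large $p$, the characters of $L/pL$ form a finite subgroup of the torus $\Hom(L',\RR/\ZZ)$. Each nonzero element of $L'$ is nontrivial on almost all of these subgroups, so by Weyl's criterion they equidistribute. The set of all $\chi$ in the torus which satisfy \eqref{half} and $\sum_i\{\chi(\eta_i)\}=2$ is open, and it misses these subgroups. Hence this set is empty.

Let $\Omega$ be the open convex cone of linear forms on $L'_\RR$ which are positive on $\cA$. No $\chi\in\Omega$ is negative on two of the $\eta_i$, since otherwise a small multiple of $\chi$ would lie in the above set. After renumbering, some $\chi\in\Omega$ has the signs $(+,+,-)$ on $(\eta_1,\eta_2,\eta_3)$. Suppose that some $\chi'\in\Omega$ is negative on $\eta_1$. Perturbing it, we may assume that its signs are $(-,+,+)$. On the segment from $\chi$ to $\chi'$ the value at $\eta_2$ stays positive. So just after the value at $\eta_1$ changes sign, the signs are $(-,+,-)$, a contradiction. The same applies to $\eta_2$. By duality of cones, $\eta_1,\eta_2\in\sigma$. Let $d_1,d_2>0$ be their degrees.

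Let $\psi$ be a character of $L'/L$, and put $c_i:=\{\psi(\eta_i)\}$. We claim that
\begin{equation}\label{ineq}
c_1+c_2+\tfrac12(d_1+d_2)\leq1.
\end{equation}
Otherwise there is $0<\lambda<\frac12$ such that both numbers $c_i+\lambda d_i$ are less than $1$ and their sum exceeds $1$. Indeed, take $\lambda$ small if $c_1+c_2\geq1$, and otherwise slightly beyond the value at which the sum equals $1$. If we extend $\deg$ linearly to $L'_\RR$, then $\psi+\lambda\deg$ lies in the set which we have shown to be empty. This proves \eqref{ineq}.

If neither $\eta_1$ nor $\eta_2$ lies in $L$, then some $\psi$ is nonzero on both, because a group is not the union of two proper subgroups. Then $\psi$ or $-\psi$ violates \eqref{ineq}. So we may assume that $\eta_1\in L$, and hence $d_1\geq1$. Now \eqref{ineq} gives $c_2<\frac12$ for all $\psi$. Applying this to $\pm\psi$, we get $\eta_2\in L$. Finally, \eqref{ineq} forces $d_1=d_2=1$. Thus $\eta_1,\eta_2\in\cA$, contrary to the choice of the $h_i$.
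\end{proof}

\begin{Proposition}\label{box}
Let $Q$ be a normal polytope, $R:=\KK[Q]/\mm^3$ and $\mm_R^\vee:=\Hom_\KK(\mm_R,\KK)$. There is a lattice simplex $\Delta$, independent of $\KK$, such that the quotient of $\KK[\Delta]$ by the monomials of the vertices is isomorphic to
\[
R\ltimes(\mm_R^\vee\oplus\KK^c)
\]
for some $c\geq 0$. In particular, $R$ is a retract of this quotient, if the gradings are disregarded.
\end{Proposition}

\begin{proof}
Take $p$ as in Lemma~\ref{carry}, and so large that reduction modulo $p$ is injective on $\{0\}\cup\pm\cA\cup\pm(\cA+\cA)$. List the elements of $\mathcal X_p$ as $\chi_1,\dots,\chi_n$, repeating each of them $p$ times. They embed $L/pL$ into $(\RR/\ZZ)^n$. Let $\widetilde L\subset\RR^n$ be the preimage of this subgroup. Because of the repetitions, the sum of the coordinates is an integer on $\widetilde L$. So the unit vectors span a lattice simplex $\Delta$ with $\KK[\Delta]=\KK[\RR^n_{\geq0}\cap\widetilde L]$.

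The quotient by the vertices has a basis of monomials $e_h$, for $h\in L/pL$, with exponents $(\{\chi_i(h)\})_i$. We have $e_he_{h'}=e_{h+h'}$ if
\[
\{\chi(h)\}+\{\chi(h')\}<1\qquad\text{for all }\chi\in\mathcal X_p,
\]
and $e_he_{h'}=0$ otherwise. Suppose that $h,h'\neq0$ and that the product is nonzero. Then $h+h'\neq0$ by Lemma~\ref{carry}~(a). By Lemma~\ref{carry}~(b), the triple $(h,h',-h-h')$ is a permutation of $(u,v,-u-v)$ with $u,v\in\cA$. Conversely, by \eqref{half} any two members of such a triple have a nonzero product.

Hence the nonzero products of basis elements other than $1$ are exactly
\[
e_ue_v=e_{u+v},\qquad e_ue_{-u-v}=e_{-v}\qquad(u,v\in\cA).
\]
So the elements indexed by $\{0\}\cup\cA\cup(\cA+\cA)$ span $R$, and the others span an ideal with square zero. In this ideal, the elements indexed by $-\cA$ and $-(\cA+\cA)$ span a copy of $\mm_R^\vee$, and each remaining one spans a copy of $\KK$.
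\end{proof}

We recall some results of L\"ofwall \cite{Lo}. Let $R$ be generated in degree one, and let $U$ be the subalgebra of $\mathcal E:=\Ext_R(\KK,\KK)$ generated by $\mathcal E^1$. Then $U$ is the quadratic dual of $R$, and $\Hilb_U=\delta_0^R(\KK)$. Since $U$ is a Hopf subalgebra, $\mathcal E$ is a free $U$-module. Moreover, if $\mm_R^3=0$, then
\begin{equation}\label{lofwall}
\frac1{P_R}=\frac{1+s^{-1}}{\Hilb_U(s)}-\frac{\Hilb_R(-s)}s.
\end{equation}
Trivial extensions of such rings by dual modules were used by B\o gvad \cite{Bo} to obtain Gorenstein rings with transcendental Poincar\'e series. The next computation is of the same kind.

\begin{Theorem}\label{simplex}
For every normal polytope $Q$ there is a lattice simplex $\Delta$ such that, over every field,
\[
1/P_{\KK[\Delta]}\sim1/\delta_0^{\KK[Q]}(\KK).
\]
\end{Theorem}

\begin{proof}
Tensor $\KK[Q]$ with two copies of $\KK[a,b,c]/(ac-b^2)$. The result is again the Ehrhart ring of a normal polytope, and we apply Proposition~\ref{box} to it. Let $R$ and $\Delta$ be the resulting ring and simplex, and let $U\subset\mathcal E$ be as above.

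The quadratic dual of $\KK[a,b,c]/(ac-b^2)$ is a Clifford algebra. It is free over the polynomial ring in one central element of degree two. So $\Hilb_U\doteq\delta_0^{\KK[Q]}(\KK)$, and $U$ contains a regular sequence of two central elements of positive degree. These elements annihilate $\Ext_U(\KK,-)$, and therefore $\Ext^0_U(\KK,U)=\Ext^1_U(\KK,U)=0$.

The algebra $U$ has the space of generators $R_1^*$ and the space of relations $R_2^*$. So this vanishing says that
\[
0\to U\to U\otimes R_1\to U\otimes R_2
\]
is exact. Here both maps are right multiplication by $\sum_x\xi_x\otimes x$, for dual bases $(\xi_x)$ of $U_1$ and $(x)$ of $R_1$. By freeness, the sequence stays exact when $U$ is replaced by $\mathcal E$.

Up to sign, $\mathcal E\otimes R_1\to\mathcal E\otimes R_2$ is the connecting map for $\Ext_R(-,\KK)$ and the sequence $0\to R_1^*\to\mm_R^\vee\to R_2^*\to0$. We have just seen that its kernel has the series $sP_R$. Hence
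\[
P^R_{\mm_R^\vee}=(\dim R_2-s\dim R_1+s+s^2)\,P_R.
\]
Let $\bar S$ be the quotient of $\KK[\Delta]$ by the vertices. Its Poincar\'e series does not depend on a grading. By Proposition~\ref{box} and Lemma~\ref{retract}~(b), the difference $1/P_{\bar S}-1/P_R$ is a polynomial. The monomials of the vertices form a regular sequence of elements of degree one in $\KK[\Delta]$. Thus \eqref{nagata} and \eqref{lofwall} give
\[
1/P_{\KK[\Delta]}\sim1/P_{\bar S}\sim1/P_R\sim1/\Hilb_U.\qedhere
\]
\end{proof}

\section{Applications}\label{applications}

Combining the preceding sections, we obtain the main result.

\begin{Theorem}\label{main}
Let $G$ be a quotient of $\ZZ\langle x_1,\dots,x_g\rangle$ by finitely many homogeneous relations, where $g\geq1$ and $\deg x_i=1$. Then there exist a normal lattice polytope $Q$ and a lattice simplex $\Delta$ such that, for every field $\KK$,
\[
\frac1{P_{\KK[Q]}(s)}\ \sim\ \frac1{P_{\KK[\Delta]}(s)}\ \sim\ \Hilb_{G\otimes\KK}(s^{4g}).
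\]
\end{Theorem}

\begin{proof}
The ring $A'$ of Proposition~\ref{ideal} is the Ehrhart ring of a normal polytope, and it is Koszul over every field. Apply Theorem~\ref{transfer} to $A'$ and $J$. We get a normal polytope $Q$ for which \eqref{two} holds with $\varepsilon\sim\Hilb_{G\otimes\KK}(s^{4g})$. So both $1/P_{\KK[Q]}$ and $1/\delta_0^{\KK[Q]}(\KK)$ are equivalent to this series. Theorem~\ref{simplex} now provides $\Delta$.
\end{proof}

\begin{Corollary}\label{irrational}
We have:
\begin{enumerate}
\item[(a)] There are a normal lattice polytope and a lattice simplex whose Ehrhart rings have, over every field, a Poincar\'e series which is transcendental over $\QQ(s)$. These series satisfy no nontrivial linear differential equation with polynomial coefficients.
\item[(b)] There is a finite abelian group $\Gamma\subset\mathrm{GL}_n(\CC)$ such that the Poincar\'e series of $\CC[x_1,\dots,x_n]^\Gamma$ has the same properties.
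\end{enumerate}
\end{Corollary}

\begin{proof}
(a) Apply Theorem~\ref{main} to the ring of Example~\ref{partitions} below. Each of the two Poincar\'e series is obtained from $\prod_{j\geq1}(1-s^{16j})^{-1}$ by an invertible fractional linear transformation over $\QQ(s)$. Hence it is meromorphic in the unit disc and has the unit circle as its natural boundary. This is impossible for an algebraic function, and for a solution of such a differential equation.

(b) In the proof of Proposition~\ref{box} we have $\ZZ^n\subset\widetilde L\subset\frac1p\ZZ^n$. So $\CC[\Delta]$ is the ring of invariants of the character group of $\frac1p\ZZ^n/\widetilde L$, acting diagonally on the polynomial ring $\CC[\frac1p\ZZ^n_{\geq0}]$.
\end{proof}

Theorem~\ref{transfer} is already of interest when $A$ is a polynomial ring. D'Al\`i and Venturello \cite{DV} constructed Gorenstein algebras, as trivial extensions, whose Koszulness depends on the characteristic. The same dependence occurs for normal polytopes.

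\begin{Corollary}
There is a normal polytope $Q$ such that $\KK[Q]$ is Koszul if and only if $\operatorname{char}\KK\neq2$.
\end{Corollary}

\begin{proof}
The Stanley--Reisner ideal of the six-vertex triangulation of the real projective plane is generated by ten cubics. As is well known, its regularity is $4$ in characteristic $2$, and $3$ otherwise. Let $J$ be its product with the ideal $(y_1y_2y_3,y_4y_5y_6)$ in six new variables, which has regularity $5$. Then $J$ is squarefree, hence integrally closed, and it is generated in degree $d=6$. Its regularity is $d+3$ in characteristic $2$, and $d+2$ otherwise. So in Theorem~\ref{transfer} we have $\varepsilon=0$ exactly when $\operatorname{char}\KK\neq2$. By \eqref{two}, $\varepsilon=0$ is equivalent to $P_B=\delta_0^B(\KK)$, which says that $B$ is Koszul.
\end{proof}

\section{An example and further remarks}\label{examples}

It remains to give the ring used in Corollary~\ref{irrational}. It is a variant of a monoid of Kobayashi \cite{Ko}.

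\begin{Example}\label{partitions}
Let
\[
G=\ZZ\langle a,b,c,d\rangle/(bda-abd,\ bdc-aca,\ acc).
\]
Multiplying $a^{n+1}ca^nc$ on the left by $bd$ gives $a^{n+2}ca^{n+1}c$ in $G$, so all these words vanish. The same computation resolves the only nontrivial overlaps of the rewriting rules
\[
bda\to abd,\qquad bdc\to aca,\qquad a^{n+1}ca^nc\to0\quad(n\geq0).
\]
The rules are decreasing for the degree lexicographic order with $b>a$. By the diamond lemma, the words which contain no left-hand side form a basis over every field.

The basis words in $a$ and $c$ alone are the words $a^{n_1}c\,a^{n_2}c\cdots a^{n_k}c\,a^n$ with $n_1\leq\dots\leq n_k$. The nonempty ones are counted by
\[
Y(t)=\frac1{1-t}\prod_{j\geq1}\frac1{1-t^j}-1.
\]
The words in $b$ and $d$ are counted by $V=1/(1-2t)$, and those which do not end in $bd$ by $V'=(1-t^2)V$. Cutting a basis word into maximal blocks of the two kinds, we get
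\[
\Hilb_{G\otimes\KK}(t)=V+\frac{VV'\,Y}{1-(V'-1)Y}.
\]
This is an invertible fractional linear transform over $\QQ(t)$ of the partition series $\prod_{j\geq1}(1-t^j)^{-1}$.
\end{Example}

The polytopes produced by our proofs have very large dimension, and we have made no attempt to reduce it. The rings $\KK[\Delta]$ are not Gorenstein, and we have no control over this property for $\KK[Q]$. This leaves the following questions.

\begin{Problem}
What is the smallest dimension of a normal toric ring with irrational Poincar\'e series? Can such a ring be Gorenstein? Can it be the ring of invariants of a cyclic group?
\end{Problem}

\end{document}
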